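\documentclass[11pt]{amsart}
\usepackage{latexsym, amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The multi-matrix Itzykson--Zuber integral]{The multi-matrix Itzykson--Zuber integral need not have a large $N$ limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
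We give explicit tuples of matrices which converge in noncommutative law but whose Itzykson--Zuber free energy has no limit. It follows that a Haar unitary, taken together with convergent deterministic matrices, need not satisfy a large deviation principle; the same is true of a GUE matrix. The oscillation can occur at any coupling greater than $1$. We also prove that the limit always exists at coupling less than $1/2$, and that $1$ is the exact threshold as the relative rank of the matrices tends to zero.
\end{abstract}
\maketitle

\section{Introduction}

The large $N$ behavior of matrix integrals is well understood for one matrix, and for several matrices when the interaction is small or convex (see \cite{GZ}, \cite{CGM}, \cite{GN}, \cite{GS}). Outside of these regimes, even the existence of a limit is a basic open problem. Here we consider this problem for integrals over the unitary group which involve deterministic matrices. The simplest of these is the Itzykson--Zuber integral of two $m$-tuples $A,B$ of self-adjoint $N\times N$ matrices, whose free energy is
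$$I(A,B)=\frac1{N^2}\log\int_{\U(N)}\exp\Big(N^2\sum_{i=1}^m\tr(A_iUB_iU^*)\Big)\,dU.$$
Must $I(A^N,B^N)$ converge if $A^N$ and $B^N$ do? (A sequence of tuples \emph{converges} if it is bounded in operator norm and the normalized trace of each word in its entries has a limit. We then call the sequence a \emph{model} of the limiting law.) Guionnet and Zeitouni \cite{GZ} proved that it must when $m=1$. Collins, Guionnet and Maurel-Segala \cite{CGM} proved it for every $m$ when the matrices are small enough. We show that it fails in general. Our matrices are built from the discrete Fourier transform modulo a prime $p$, and their free energy detects the residue of $p$ modulo $4$.

It is then natural to ask how weak the interaction has to be for the limit to exist. We measure its strength by the \emph{coupling}
$$\kappa(A,B)=\sum_{i=1}^m\osc(A_i)\osc(B_i),$$
where $\osc$ denotes the diameter of the spectrum. We prove that the limit exists if the coupling stays below $1/2$. For tuples of rank at most $\theta N$, it exists if the coupling stays below $1-6\theta$. Our counterexamples have coupling as close to $1$, and relative rank as close to $0$, as we please. Thus the threshold for low rank tuples is exactly $1$.

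A second reason for considering the question comes from free entropy. The orbital free pressure of \cite{HU} and the conditional entropy of \cite{JP} are defined by a $\limsup$ along a chosen model of a law. In the amenable case the choice is known not to matter (see \cite{HMU}). Our examples show that in general it does matter, and that the $\limsup$ need not be a limit. We do not settle the corresponding problem for GUE matrices alone, which is discussed in the last section.

The closest earlier results concern optimization rather than integration. Jung \cite{Jung} showed that a non-amenable law has non-conjugate models, and the consequences of this phenomenon for optimal transport and for quantifier elimination are studied in \cite{GJNS} and \cite{FJP}. The device of comparing an embedding with its composition with an automorphism is taken from Brown \cite{Brown} and from Goldbring, Hart and Sinclair \cite{GHS}, who use it to obstruct the extension of an embedding to a crossed product. At very large coupling, the passage from optimization to integration is just Laplace's method (see Theorem \ref{amenable}). Near the threshold the volume term is as large as the interaction, and both have to be estimated.

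Throughout, $\Tr$ is the usual trace on matrices, $\tr$ is the normalized trace, $\|\cdot\|$ is the operator norm, and $\|x\|_2=\tr(x^*x)^{1/2}$. For a tuple we set $\|A\|_2^2=\sum_i\|A_i\|_2^2$. The \emph{rank} of a tuple is the dimension of the span of the ranges of its entries. Note that $I(A,B)$ is unchanged if either tuple is conjugated by a unitary. We will twice use the following two standard facts. First, if $N\geq 2p$, then the upper left $p\times p$ corner $Z$ of a Haar unitary in $\U(N)$ has a density proportional to
\begin{equation}\label{density}
\det(1-Z^*Z)^{N-2p}
\end{equation}
on the open unit ball of $M_p(\C)$; see \cite{ZS}, \cite{Collins}. Second, the norm of a $p\times p$ matrix of independent centered complex Gaussians of variance $1/p$ tends to $2$ in probability, and has moments bounded independently of $p$.

\section{Oscillation}

Our examples come from the Weil representation, for which we refer to \cite{Ger} and \cite{Howe}. Let $p\geq5$ be prime and write $e(x)=\exp(2\pi ix/p)$ for $x\in\F_p$. Define unitaries on $\ell^2(\F_p)$ by
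$$(Qf)(x)=e(x^2/2)f(x),\qquad (Ff)(x)=p^{-1/2}\sum_y e(xy)f(y),\qquad R=FQF^*.$$
The Weil representation is a unitary representation $\omega$ of $\SL_2(\F_p)$ on this space. It sends $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ to $Q$ and $l=\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$ to $R$, and it satisfies $|\Tr\omega(g)|^2=|\ker(g-1)|$. Consider the operator
$$\Phi(Z)=\tfrac14\big(QZQ+Q^*ZQ^*+RZR+R^*ZR^*\big),$$
which is a self-adjoint contraction on the Hilbert space $(M_p(\C),\|\cdot\|_2)$.

\begin{lemma}\label{weil}
The pair $(Q,R)$ converges in $*$-moments as $p\to\infty$. Moreover, there is $\gamma\in(0,1)$, independent of $p$, such that:
\begin{enumerate}
\item if $p\equiv1\pmod 4$, then there is a unitary $D$ with $\Phi(D)=D$ and $\tr(D^2)=1/p$;
\item if $p\equiv3\pmod4$, then $\Phi\leq1-\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
A word in $Q^{\pm1},R^{\pm1}$ is the image under $\omega$ of the reduction of a fixed $g\in\SL_2(\Z)$. If $g=1$, its normalized trace is $1$. If $g\neq1$, then the reduction is nontrivial for large $p$, and the normalized trace has modulus at most $p^{-1/2}$. This proves convergence.

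Suppose that $p\equiv1\pmod4$. Choose $j\in\F_p$ with $j^2=-1$ and set $(Df)(x)=f(jx)$. Then $DQD^*=Q^*$ and $DFD^*=F^*$. The operator $D^2=F^2$ is the reflection $f(x)\mapsto f(-x)$, which has trace $1$ and commutes with $Q$. Hence $DRD^*=F^*Q^*F=R^*$. It follows that $QDQ=D=RDR$, so $\Phi(D)=D$.

Now suppose that $p\equiv3\pmod4$. Let $\alpha$ be the automorphism of $\SL_2(\F_p)$ given by conjugation by $\operatorname{diag}(1,-1)$; it inverts both $u$ and $l$. Then $\rho(g)Z=\omega(g)Z\omega(\alpha(g))^*$ defines a unitary representation on $M_p(\C)$, and $\Phi$ is the average of $\rho(u^{\pm1})$ and $\rho(l^{\pm1})$. By Selberg's theorem, there is $\gamma\in(0,1)$, independent of $p$, such that this average is at most $1-\gamma$ in every unitary representation of $\SL_2(\F_p)$ without nonzero invariant vectors; see \cite[Section 4.4]{Lub}. It remains to check that $\rho$ has no such vector.

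If $QZQ=Z$, then $Z_{xy}=0$ unless $x^2+y^2=0$. Since $-1$ is not a square, $Z$ is a multiple of the projection onto $\delta_0$. If $Z\neq0$ and $RZR=Z$ as well, then $\delta_0$ is an eigenvector of $R$. This is impossible, since $\langle R\delta_0,\delta_0\rangle=p^{-1}\sum_xe(x^2/2)$ has modulus $p^{-1/2}$.
\end{proof}

We are ready for the main theorem.

\begin{thm}\label{main}
For all $\lambda>1$ and $\theta_0>0$, there are self-adjoint $5$-tuples $A^N,B^N$ of rank at most $\theta_0N$ such that $(A^N,B^N)$ converges, $\kappa(A^N,B^N)\leq\lambda$ for all $N$, and $I(A^N,B^N)$ does not converge.
\end{thm}

\begin{proof}
Choose $\eta\in(0,1)$ with $1+8\eta\leq\lambda$. Then choose $\mu>0$ so that
$$\nu_-:=\mu(1+\eta-\eta\gamma)<1<\mu(1+\eta)=:\nu_+.$$
Note that $\mu<1$. Let $\theta\leq\theta_0$ be the reciprocal of a large integer, to be specified at the end. For $N\geq5/\theta$, let $p$ be the largest prime with $p\leq\theta N$; for smaller $N$ we take all matrices to be zero. Regard $M_p(\C)$ as the upper left corner of $M_N(\C)$, with unit $P$, and set
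\begin{align*}
A^N&=\mu\big(P,\ \tfrac\eta2\re Q,\ -\tfrac\eta2\im Q,\ \tfrac\eta2\re R,\ -\tfrac\eta2\im R\big),\\
B^N&=\big(P,\ \re Q,\ \im Q,\ \re R,\ \im R\big).
\end{align*}
Since $p/N\to\theta$, Lemma \ref{weil} shows that $(A^N,B^N)$ converges. Its coupling is at most $\mu(1+8\eta)\leq\lambda$.

If $g=a+ib$ with $a,b$ self-adjoint, then $\frac12(gZg+g^*Zg^*)=aZa-bZb$. Consequently $\sum_iA_i^NZB_i^N=TZ$ for $Z\in M_p(\C)$, where $T=\mu(1+\eta\Phi)\geq0$. Thus
\begin{equation}\label{corner}
\exp\big(N^2I(A^N,B^N)\big)=\E\exp\big(N\Tr(Z^*TZ)\big),
\end{equation}
where $Z$ has the density \eqref{density}. We now restrict attention to the dimensions $N=p/\theta$ with $p$ prime. Each odd residue class modulo $4$ contains infinitely many primes. It therefore suffices to show that, for small $\theta$, the free energy is $O(\theta^2)$ along one class and at least a fixed positive multiple of $\theta$ along the other.

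First let $p\equiv3\pmod4$, so that $T\leq\nu_-$. Assume that $4\theta\leq1-\nu_-$; in particular $\theta<1/4$. Since $\det(1-Z^*Z)\leq\exp(-\Tr Z^*Z)$, we have
$$\int_{\|Z\|<1}e^{N\Tr(Z^*TZ)}\det(1-Z^*Z)^{N-2p}\,dZ\leq\Big(\frac{\pi}{N(1-2\theta-\nu_-)}\Big)^{p^2}.$$
To bound the normalizing constant from below, we use $1-t\geq e^{-2t}$ for $0\leq t\leq1/2$:
$$\int_{\|Z\|<1}\det(1-Z^*Z)^{N-2p}\,dZ\geq\int_{\|Z\|^2\leq1/2}e^{-2N\Tr Z^*Z}\,dZ=(1-o(1))\Big(\frac{\pi}{2N}\Big)^{p^2}.$$
The last equality holds because a $p\times p$ Gaussian matrix with entries of variance $1/(2N)$ has squared norm tending to $2\theta<1/2$. Hence, along these primes,
\begin{equation}\label{upper}
\limsup I(A^N,B^N)\leq\theta^2\log\frac4{1-\nu_-}.
\end{equation}

Now let $p\equiv1\pmod4$, so that $TD=\nu_+D$. Since $\nu_+>1$, we can choose $0<\delta<r$ with $r+\delta<1$ and
$$c:=\nu_+(r-\delta)^2+\log\big(1-(r+\delta)^2\big)>0.$$
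These choices do not depend on $\theta$. Consider the ball $\|Z-rD\|\leq\delta$. On this ball $|\Tr(D^*Z)|\geq p(r-\delta)$. As $T\geq0$, it follows that $\Tr(Z^*TZ)\geq p\nu_+(r-\delta)^2$. On the same ball,
$$\det(1-Z^*Z)^{N-2p}\geq\big(1-(r+\delta)^2\big)^{pN}.$$
The volume of the ball is $\delta^{2p^2}$ times that of the unit ball, and the normalizing constant of \eqref{density} is at most the volume of the unit ball. By \eqref{corner},
\begin{equation}\label{lower}
I(A^N,B^N)\geq c\theta+2\theta^2\log\delta.
\end{equation}
For small enough $\theta$, the right side of \eqref{lower} exceeds that of \eqref{upper}.
\end{proof}

By the \emph{empirical law} of a tuple of matrices we mean the family of normalized traces of all words in its entries and their adjoints. We give the space of laws the topology of pointwise convergence.

\begin{cor}\label{haar}
Let $A^N,B^N$ be as in Theorem \ref{main} and let $U_N$ be a Haar unitary. The empirical law of $(A^N,U_NB^NU_N^*)$ does not satisfy a large deviation principle at speed $N^2$.
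\end{cor}

\begin{proof}
These laws lie in a compact set, on which $\sum_i\tr(a_ib_i)$ is a continuous function of the law of $(a,b)$. By Varadhan's lemma, a large deviation principle would force $I(A^N,B^N)$ to converge.
\end{proof}

There is a Gaussian version of this, which needs only one random and two deterministic matrices. Let $Y^N=(Q\oplus1,R\oplus1)\in M_N(\C)^2$, where now $p$ is the largest prime with $p\leq N$. This sequence converges in $*$-moments. Let $X^N$ be a GUE matrix, with density proportional to $\exp(-\frac N2\Tr X^2)$. For a set $O$ of laws, write $P_N(O)$ for the probability that the empirical law of $(X^N,Y^N)$ lies in $O$.

\begin{prop}\label{gue}
There is a law $\nu$ such that, as $O$ ranges over the neighborhoods of $\nu$,
$$\inf_O\liminf_N\frac{\log P_N(O)}{N^2}=-\infty\qquad\text{and}\qquad\inf_O\limsup_N\frac{\log P_N(O)}{N^2}>-\infty.$$
In particular, the empirical law of $(X^N,Y^N)$ does not satisfy a large deviation principle at speed $N^2$.
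\end{prop}

\begin{proof}
Take a sequence of primes $N=p\equiv1\pmod4$ along which $(D,Q,R)$ converges in $*$-moments. Set $t=\gamma/4$ and $X'=\re D+tX^N$. By asymptotic freeness \cite[Section 5.4]{AGZ}, the empirical law of $(X',Q,R)$ converges in probability to some law $\nu$.

The relative entropy of the distribution of $X'$ with respect to that of $X^N$ is
$$h_N=\tfrac{N^2}2\big(\|\re D\|_2^2+t^2-1-2\log t\big)\leq CN^2.$$
If an event has probability $q>0$ for $X'$, then it has probability at least $\exp(-(h_N+\log2)/q)$ for $X^N$. For the event defined by a neighborhood of $\nu$ we have $q\to1$. This proves the assertion about the $\limsup$.

Since $\Phi$ commutes with taking adjoints, $\Phi(\re D)=\re D$. Also $\|\re D\|_2^2\to1/2$. Thus the first variable $x$ of $\nu$ satisfies
$$\|x-\Phi(x)\|_2\leq2t<\gamma\|x\|_2.$$
The condition $\|x-\Phi(x)\|_2<\gamma\|x\|_2$ defines a neighborhood of $\nu$. By Lemma \ref{weil}(2), no matrix satisfies it when $N$ is a prime congruent to $3$ modulo $4$. This proves the assertion about the $\liminf$. Under a large deviation principle, both quantities would equal minus the rate at $\nu$.
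\end{proof}

\section{Convergence at Weak Coupling}

In this section we show that the coupling in Theorem \ref{main} cannot be lowered much. Both of our convergence proofs follow the method of Guionnet and Shlyakhtenko \cite{GS}. We run a diffusion which reaches equilibrium in a time independent of $N$, and we use asymptotic freeness to control it on bounded time intervals.

We use asymptotic freeness in the following form; see \cite[Section 5.4]{AGZ}. Take a convergent deterministic tuple and finitely many independent random tuples. Suppose that each random tuple is invariant in distribution under unitary conjugation, has bounded norm with probability tending to one, and converges in law in probability. Then the joint empirical law converges in probability to the free product of the limits.

We start with tuples of small rank, where the result matches Theorem \ref{main}.

\begin{thm}\label{lowrank}
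Let $\theta>0$ and $\kappa<1-6\theta$. Suppose that $A^N$ and $B^N$ are convergent self-adjoint tuples of rank at most $\theta N$, with $\kappa(A^N,B^N)\leq\kappa$. Then $I(A^N,B^N)$ converges.
\end{thm}

\begin{proof}
Let $p=\lfloor\theta N\rfloor$. After conjugating, we may assume that both tuples lie in the corner $M_p(\C)$, and they converge as tuples in $M_p(\C)$. Each entry has $0$ in its spectrum as an $N\times N$ matrix, so its norm is at most the diameter of that spectrum. Hence $TZ=\sum_iA_i^NZB_i^N$ defines a self-adjoint operator of norm at most $\kappa$ on $(M_p(\C),\|\cdot\|_2)$, and \eqref{corner} holds for this $T$.

We first remove the singularity of \eqref{density}. Let $h(t)=-\log(1-t^2)-t^2$ for $|t|<1$, and let $h(t)=\infty$ otherwise. This function is even and convex. For $s\in[0,1]$, set
$$\Xi_h(s)=\int_{M_p(\C)}\exp\Big(-(N-2p)\Tr\big(Z^*Z+h(|Z|)\big)+sN\Tr(Z^*TZ)\Big)\,dZ,$$
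so that $N^2I(A^N,B^N)=\log(\Xi_h(1)/\Xi_h(0))$. Put $c=1-2\theta-\kappa$. Since $c>4\theta$, we can fix $r$ with $2\sqrt{\theta/c}<r<1$. Let $k$ be the $C^1$ function which agrees with $h$ on $[-r,r]$ and is affine on each of the two remaining half-lines.

For $f\in\{h,k\}$, the function $\Tr f(|Z|)$ is convex, being half the trace of $f$ applied to the self-adjoint matrix $\left(\begin{smallmatrix}0&Z\\Z^*&0\end{smallmatrix}\right)$. So the integrand of $\Xi_f(s)$ is $\exp(-cN\Tr Z^*Z)$ times an even log-concave function. The Gaussian correlation inequality \cite{Royen} says that two symmetric convex sets are positively correlated under any centered Gaussian measure. Apply it to the ball $\|Z\|\leq r$ and the superlevel sets of the log-concave factor. We find that the ball carries at least as large a proportion of $\Xi_f(s)$ as it does of $\int\exp(-cN\Tr Z^*Z)\,dZ$. The latter proportion tends to $1$, by the choice of $r$. Since $h$ and $k$ give the same integrand on the ball, $\Xi_h(s)/\Xi_k(s)\to1$.

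Let $\E_s$ denote expectation for the probability measure given by the integrand of $\Xi_k(s)$, and let $H(Z)=\tr(Z^*TZ)$, the trace being normalized on $M_p(\C)$. Differentiating in $s$, we obtain
$$I(A^N,B^N)=\frac pN\int_0^1\E_sH\,ds+o(1).$$
It is thus enough to prove that $\E_sH$ is uniformly bounded and converges for each $s$.

The measure in question is proportional to $\exp(-NpV(Z))\,dZ$, where
$$V(Z)=(1-2p/N)\big(\|Z\|_2^2+\tr k(|Z|)\big)-sH(Z).$$
The function $V(Z)-c\|Z\|_2^2$ is convex. Write $k'(t)=t\varphi(t^2)$, with $\varphi$ bounded and continuous. Then
$$\nabla V(Z)=(1-2p/N)\big(2Z+Z\varphi(Z^*Z)\big)-2sTZ.$$
This map is Lipschitz for $\|\cdot\|_2$, uniformly in $N$. Indeed, $k'$ is Lipschitz, and a Lipschitz function acts on self-adjoint matrices with the same Lipschitz constant for $\|\cdot\|_2$.

Our measure is stationary for the equation
$$dZ_t=-\nabla V(Z_t)\,dt+2\sqrt{p/N}\,dG_t,$$
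where the entries of $G_t$ are independent complex Brownian motions of variance $t/p$. By convexity, two solutions driven by the same $G$ approach each other at rate $e^{-2ct}$. Since $\nabla V(0)=0$, It\^o's formula gives
$$\tfrac d{dt}\E\|Z_t\|_2^2\leq-4c\,\E\|Z_t\|_2^2+4\theta.$$
So both the stationary solution and the solution with $Z_0=0$ have second moment at most $\theta/c$. In particular $\E_sH$ is uniformly bounded. Moreover, for the solution with $Z_0=0$,
$$|\E H(Z_t)-\E_sH|\leq Ce^{-2ct},$$
with $C$ independent of $N$. It remains to show that $\E H(Z_t)$ converges for each fixed $t$.

Let $Z^{(n)}$ be the Euler approximation of $Z_t$ with $n$ equal steps. By the Lipschitz bound and Gronwall's inequality, $\E\|Z_t-Z^{(n)}\|_2^2\leq C_t/n$, uniformly in $N$. Now $Z^{(n)}$ is obtained from $A^N$, $B^N$ and $n$ independent Gaussian matrices by algebraic operations and applications of $\varphi$, with coefficients that converge as $N\to\infty$. Its operator norm is at most a constant times the sum of the norms of these Gaussian matrices. Thus, off an event whose contribution to $\E H(Z^{(n)})$ tends to zero, it can be approximated in norm by polynomials in these matrices, uniformly for large $N$.

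Finally, the distribution of $G$ is invariant under left and right multiplication by unitaries. Hence $\E H(Z^{(n)})$ does not change if $B^N$ is conjugated by an independent Haar unitary of $M_p(\C)$. By asymptotic freeness, $\E H(Z^{(n)})$ converges as $N\to\infty$. Letting $n\to\infty$ and then $t\to\infty$ finishes the proof.
\end{proof}

When there is no bound on the rank, the curvature of the unitary group takes the place of the convexity of the corner.

\begin{thm}\label{half}
Suppose that $A^N$ and $B^N$ are convergent self-adjoint tuples with $\kappa(A^N,B^N)\leq\kappa<1/2$. Then $I(A^N,B^N)$ converges.
\end{thm}

\begin{proof}
We drop the superscripts and set $H(U)=\sum_i\tr(A_iUB_iU^*)$. As $H$ is invariant under the center, we may integrate over $\SU(N)$. Let $\mu_s$ be the probability measure proportional to $\exp(sN^2H)\,dU$. Then $I(A,B)=\int_0^1\int H\,d\mu_s\,ds$. Since $H$ is uniformly bounded, it is enough to prove that $\int H\,d\mu_s$ converges for each $s\in[0,1]$.

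Give $\SU(N)$ the bi-invariant metric in which $t\mapsto e^{itX}U$ has speed $\|X\|_2$. Its diameter is at most $2\pi$, and its Ricci curvature is $\frac{N^2}2\|X\|_2^2$; see \cite[Appendix F]{AGZ}. The second derivative of $H$ along this geodesic at $t=0$ has modulus at most
$$\sum_i\|[X,A_i]\|_2\,\|[X,UB_iU^*]\|_2\leq\kappa\|X\|_2^2.$$
Let $P_t$ be the semigroup with generator $N^{-2}\Delta+s\nabla H\cdot\nabla$, which preserves $\mu_s$. The Bakry--\'Emery gradient bound \cite[Chapter 3]{BGL} gives
$$\|\nabla P_tH\|_\infty\leq e^{-(1/2-\kappa)t}\|\nabla H\|_\infty.$$
Therefore, if $U_t$ is the corresponding diffusion started from Haar measure,
$$\Big|\E H(U_t)-\int H\,d\mu_s\Big|\leq Ce^{-(1/2-\kappa)t},$$
with $C$ independent of $N$. Again it remains to prove convergence for fixed $t$.

Let $W_t$ be the Brownian motion with generator $N^{-2}\Delta$, started from Haar measure, and put $C_t=W_t^*AW_t$. The gradient of $H$ at $U$ is $\sum_i[A_i,UB_iU^*]U$. So we may take $U_t=W_tY_t$, where $Y_0=1$ and
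$$\tfrac d{dt}Y_t=sK(Y_t,C_t)Y_t,\qquad K(Y,C)=\sum_i[C_i,YB_iY^*].$$
Then $H(U_t)=\sum_i\tr(C_{t,i}Y_tB_iY_t^*)$. Fix $n$, put $t_j=jt/n$, and define unitaries by $Y^{(0)}=1$ and
$$Y^{(j+1)}=\exp\Big(\frac{st}nK(Y^{(j)},C_{t_j})\Big)Y^{(j)}.$$
On the matrices that occur here, $K$ is bounded in operator norm and Lipschitz for $\|\cdot\|_2$, uniformly in $N$. Also $\E\|W_a-W_b\|_2^2\leq C|a-b|$. By Gronwall's inequality, $\E\|Y_t-Y^{(n)}\|_2\leq C'n^{-1/2}$, where $C'$ depends on $t$ but not on $N$.

Uniformly in $N$, the matrix $Y^{(n)}$ is a norm limit of polynomials in $B,C_{t_0},\dots,C_{t_n}$. It therefore suffices to check that the joint law of these tuples converges in probability. Scalar factors do not affect $C_t$, so for this purpose we may replace $W_t$ by Brownian motion on $\U(N)$. Write $W_t=w_tW_0$. The increments $w_{t_{j+1}}w_{t_j}^*$ are independent and invariant under conjugation, and their spectral distributions converge by a theorem of Biane \cite{Biane}. By asymptotic freeness, the family $(w_{t_j}^*Aw_{t_j})_j$ converges in law. Conjugation by the independent Haar unitary $W_0$ makes this family asymptotically free from $B$, as required.
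\end{proof}

In both proofs the limit is computed from the two limiting laws alone. At strong coupling, amenability is exactly what is needed for the choice of model to be irrelevant. The next result is a consequence of the circle of ideas in \cite{Jung}, and we include the short argument.

\begin{thm}\label{amenable}
Let $A^N$ be a model of a self-adjoint tuple $y$ in a tracial von Neumann algebra.
\begin{enumerate}
\item If $W^*(y)$ is amenable, then $I(A^N,B^N)-I(\tilde A^N,B^N)\to0$ for every model $\tilde A^N$ of $y$ and every bounded sequence $B^N$.
\item If $W^*(y)$ is not amenable, then there is a model $\tilde A^N$ of $y$ such that $I(\beta A^N,\tilde A^N)$ fails to converge for all sufficiently large $\beta$.
\end{enumerate}
\end{thm}

\begin{proof}
In the amenable case, any two models of $y$ are unitarily conjugate up to an error tending to zero in $\|\cdot\|_2$; see \cite{Jung}. Since $|I(A,B)-I(A',B)|\leq\|A-A'\|_2\|B\|_2$, this proves (1).

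For (2), embed each matrix algebra unitally in the hyperfinite II$_1$ factor $\R$. Let $d(k,l)$ be the $\|\cdot\|_2$-distance between the unitary orbits of $A^k$ and $A^l$ in $\R$. Suppose that $d(k,l)\to0$ as $k,l\to\infty$. Then suitable conjugates of a subsequence form a bounded Cauchy sequence in $\R$, whose limit has the law of $y$. So $W^*(y)$ embeds in $\R$ and is amenable, a contradiction.

Hence there is $\varepsilon>0$ such that $d(k,l)\geq2\varepsilon$ for some arbitrarily large $k$ and $l$. If $N$ is a multiple of $2kl$, then one of $d(k,N)$ and $d(l,N)$ is at least $\varepsilon$. We thus obtain $k_j\to\infty$ and increasing even multiples $N_j$ of $k_j$ with $d(k_j,N_j)\geq\varepsilon$. Set $\tilde A^{N_j}=A^{k_j}\otimes1$, and set $\tilde A^N=A^N$ for all other $N$. This is a model of $y$. We have
$$\sum_i\tr(A_iU\tilde A_iU^*)=\tfrac12\big(\|A\|_2^2+\|\tilde A\|_2^2-\|A-U\tilde AU^*\|_2^2\big),$$
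so the $\limsup$ of $I(\beta A^N,\tilde A^N)$ along $(N_j)$ is at most $\beta(\|y\|_2^2-\varepsilon^2/2)$.

For odd $N$, we integrate only over $\|U-1\|\leq\delta$, where $\delta=\beta^{-1/2}$ and $\beta\geq1$. This set has Haar measure at least $(\delta/C)^{N^2}$ for a universal constant $C$; see \cite{Szarek}. On it, the displayed sum is at least $(1-2\delta^2)\|A\|_2^2$. So the $\liminf$ along odd $N$ is at least $(\beta-2)\|y\|_2^2-\log(C\sqrt\beta)$. For large $\beta$, this exceeds the previous bound.
\end{proof}

\begin{rmk}
Each $\tilde A^N$ in (2) is an amplification of some $A^k$, with $k\to\infty$. Hence if the operator norms of polynomials converge along $A^N$, they converge to the same limits along $\tilde A^N$. Assuming strong convergence of the two tuples therefore does not restore the limit.
\end{rmk}

\section{Concluding Remarks}

Let $\kappa_c$ be the supremum of those $\kappa$ for which $I(A^N,B^N)$ converges whenever the tuples converge and have coupling at most $\kappa$. Theorems \ref{main} and \ref{half} give $1/2\leq\kappa_c\leq1$, and we have not determined the exact value. In view of Theorem \ref{lowrank}, we expect that $\kappa_c=1$. The constant $1/2$ is the normalized Ricci curvature of $\SU(N)$, whereas the normalized spectral gap of its Laplacian tends to $1$. Closing the gap would seem to require an argument that uses more than a pointwise curvature bound.

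Proposition \ref{gue} shows that free entropy conditioned on a given model can be finite when defined with a $\limsup$ and equal to $-\infty$ when defined with a $\liminf$. It says nothing about whether these two definitions agree for Voiculescu's unconditional entropy, where there are no deterministic matrices; see \cite{BCG}, and \cite{GHR} for a recent discussion. Our method meets a real difficulty there. If one integrates over $Q$ and $R$ as well, then in every large dimension one can approximately fill the space with copies of the Weil representation for a much smaller prime congruent to $1$ modulo $4$. The unitary $D$ is then always available, and the oscillation in our example disappears. An unconditional counterexample would need matrices whose volume is increased by the absence of such a symmetry. Ando and Goldbring \cite{AG} have shown that sentences with alternating quantifiers can detect the arithmetic of $N$ without any deterministic data. We do not know whether an integral can.

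\end{document}
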